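\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=30mm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}

\title[An energy gap for closed CMC surfaces]{An energy gap above two spheres
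for closed surfaces of constant mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider closed connected surfaces $\Sigma$ immersed in $\R^3$ with constant
mean curvature $H$, and their scale-invariant energy $\cW=H^2|\Sigma|$. Round
spheres have energy $4\pi$. By the theorems of Alexandrov and Li--Yau, every
other such surface has energy at least $8\pi$, the energy of two spheres. We
show that this classical bound is not sharp: there is a universal $\kappa>0$
such that $\cW\ge4\pi(2+\kappa)$ unless $\Sigma$ is round. No bound on the genus
is assumed. Equivalently, the normalized isoperimetric ratio has no critical
value in $(1,2+\kappa)$ on closed connected immersed surfaces. A sequence of
counterexamples would converge to a pair of equal spheres. We exclude
transverse and coincident spheres by a curvature estimate, and tangent spheres
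by an explicit divergence identity that is insensitive to the number and shape
of the necks.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Sigma$ be a closed connected surface and let $x:\Sigma\to\R^3$ be a smooth
immersion with unit normal $N$. Write $\Delta$ for the Laplacian of the induced
metric and $|\Sigma|$ for the area. The immersion has constant mean curvature
$H\in\R$ if
\begin{equation}\label{eq:cmc}
 \Delta x=2HN\qquad\text{on }\Sigma.
\end{equation}
The natural size of a solution is its Willmore energy
\[
 \cW(\Sigma)=H^2|\Sigma|,
\]
which is invariant under dilations and equals $4\pi$ for round spheres.

A solution of \eqref{eq:cmc} is round if it has genus zero \cite{Hopf} or if it
is embedded \cite{Alexandrov}. Wente \cite{Wente} found solutions of genus one,
and Kapouleas \cite{Kapouleas91,Kapouleas95} found solutions of every higher
genus. In conformal parameters, \eqref{eq:cmc} is a conformally invariant
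elliptic system whose bubbles are branched covers of round spheres \cite{BC}.
The multiples of $4\pi$ are therefore the levels at which a sequence of
solutions could break up entirely into spheres.

Li and Yau \cite{LY} proved that a closed surface with a double point has
Willmore energy at least $8\pi$. Together with Alexandrov's theorem, this gives
\begin{equation}\label{eq:classical}
 \cW(\Sigma)\ge8\pi\qquad\text{for every nonround solution of \eqref{eq:cmc}.}
\end{equation}
This two-sphere threshold underlies, for example, the classification in
\cite{HHN} and the stability estimate in \cite{BZ}. Inspection of the equality
case shows that \eqref{eq:classical} is strict. It leaves open whether the
threshold is the true one: can the energy of a nonround solution be arbitrarily
close to $8\pi$? We are not aware of an earlier answer, even for a fixed
positive genus. When the genus may vary, there are known mechanisms that produce
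solutions near this level in other settings. In the three-sphere, minimal
surfaces of Lawson \cite{Lawson} converge to two crossing great spheres, and the
doublings of Kapouleas \cite{Kapouleas17} converge to a great sphere with
multiplicity two. We prove that nothing of the kind occurs in $\R^3$.

\begin{theorem}\label{thm:gap}
There is a universal constant $\kappa>0$ such that every closed connected
surface $\Sigma$ immersed in $\R^3$ with constant mean curvature is either a
round sphere or satisfies
\[
 \cW(\Sigma)\ge4\pi(2+\kappa).
\]
\end{theorem}

The theorem can be read as a statement on the isoperimetric problem. For a
closed oriented immersed surface, let $\Vol(\Sigma)=-\frac13\int_\Sigma x\cdot N$
be the algebraic volume. When it is nonzero, set
\[
 I(\Sigma)=\frac{|\Sigma|^3}{36\pi\Vol(\Sigma)^2}.
\]

\begin{corollary}\label{cor:iso}
On closed connected oriented immersed surfaces of arbitrary genus, $I$ has no
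critical value in $(1,2+\kappa)$.
\end{corollary}

\begin{remark}
Both connectedness and the absence of branch points are needed. Two unit spheres
have energy exactly $8\pi$, and so does a branched double cover of a round
sphere, which may have any genus. Our proof is by compactness and gives no
numerical value of $\kappa$. We do not know the optimal constant, or whether it
is attained by a Wente torus.
\end{remark}

We outline the argument, with $H=1$. A sequence of nonround solutions with areas
tending to $8\pi$ subconverges, as varifolds, to the sum of two unit spheres
with a common point (Proposition~\ref{prop:limit}). Since the genus may be
unbounded, there is no bound on the total curvature and no finite bubble tree.
The two spheres are transverse, coincident, or externally tangent.

In the first two cases the normals of the two spheres do not cancel at any
common point. On the other hand, concentration of curvature produces an embedded
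minimal surface, whose normal averages to zero at large scales.
Proposition~\ref{prop:curvature} shows that the average normal cannot pass from
the one behavior to the other as the scale varies. The decay estimate behind it
follows the blow-up method of Simon \cite{Simon93b} for cylindrical cones. That
method has been developed near pairs of planes by Wickramasekera
\cite{Wickramasekera} for stable hypersurfaces, and by Becker-Kahn, Minter and
Wickramasekera \cite{BMW} for stationary varifolds. It requires points of
density two all along the axis of the cone. In our situation the orientation
supplies them, and we give a complete proof of the version that we use.

For tangent spheres the normals do cancel, and necks are locally possible. A
single neck is excluded by the balancing of forces \cite{KKS}. The sheets of an
immersed surface can cross, however, so there may be many necks whose forces
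have both signs. The main new ingredient is Lemma~\ref{lem:identity}. It writes
the area element as a divergence, up to terms that are quadratic in the
deviation from two spheres. The leading term has a sign: any configuration of
necks \emph{lowers} the area, up to an error that is quadratic in the
perturbation far from the necks. The Li--Yau inequality has the opposite sign,
and the nondegeneracy of the sphere modulo translations then gives a
contradiction.

Surfaces of fixed genus with Willmore energy near $8\pi$ have been described
without reference to \eqref{eq:cmc}. Lamm and Nguyen \cite{LN} treat spheres
with a double point, and Scharrer, Schlierf and West \cite{SSW} classify the
bubbles of sequences with degenerating conformal class. The closest analogue of
Theorem~\ref{thm:gap} is a theorem of Weth \cite{Weth}. It states that the
energies of sign-changing solutions of the Yamabe equation on $\R^n$ stay a
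definite amount above twice the ground-state energy.

Section~\ref{sec:prelim} fixes notation and lists the cones that can occur.
Section~\ref{sec:crossing} contains the curvature estimate, and
Section~\ref{sec:tangent} treats tangent spheres. Theorem~\ref{thm:gap} and
Corollary~\ref{cor:iso} are proved in Section~\ref{sec:gap}.

\section{Notation and background results}\label{sec:prelim}

\subsection{Surfaces and the first variation}

From now on a \emph{surface} is a smooth oriented surface without boundary,
properly immersed in $\R^3$ and satisfying \eqref{eq:cmc} for some constant $H$.
It need not be compact or connected. For $U\subset\R^3$ we write $\Sigma\cap U$
for $x^{-1}(U)$, so that areas and integrals count multiplicity. A \emph{double
point} is a point of $\R^3$ with at least two preimages. The shape operator is
$A=-dN$, with $\tr A=2H$. We denote by $B_r(o)$ the open ball, by $B_r$ the ball
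centered at $0$, and by $S(c)$ the unit sphere centered at $c$. When $H=1$ we
put
\[
 w=x+N.
\]
On $S(c)$ the normal points inward and $w\equiv c$.

For a compact domain $\Omega\subset\Sigma$ with outward conormal $\eta$ and a
Lipschitz vector field $X$, equation \eqref{eq:cmc} gives
\begin{equation}\label{eq:first}
 \int_\Omega\bigl(\diver_\Sigma X+2HX\cdot N\bigr)=\int_{\partial\Omega}X\cdot\eta,
 \qquad \diver_\Sigma X=\diver X-N\cdot D_NX.
\end{equation}
In particular, $e^{2|H|r}r^{-2}|\Sigma\cap B_r(o)|$ is nondecreasing in $r$. We
also use Simon's form of the monotonicity formula \cite{Simon93a}. Let
$o\in\R^3$ have $k\ge0$ preimages, and put $R=|x-o|$ and $p=(x-o)\cdot N$.
Taking $X=\chi(R)R^{-2}(x-o)$ in \eqref{eq:first} gives
\begin{equation}\label{eq:mono}
 2\pi k\chi(0)+2\int_\Sigma\chi(R)\Bigl(\frac{p^2}{R^4}+\frac{Hp}{R^2}\Bigr)
 =-\int_\Sigma\frac{\chi'(R)}R\Bigl(1-\frac{p^2}{R^2}\Bigr)
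\end{equation}
for every Lipschitz function $\chi$ on $[0,\infty)$, compactly supported unless
$\Sigma$ is closed.

Suppose that $\Sigma$ is closed and $H=1$. Then $R^2+2p=|w-o|^2-1$. The choice
$\chi=1$ gives the Li--Yau inequality with its remainder,
\begin{equation}\label{eq:LY}
 |\Sigma|=4\pi k+\int_\Sigma\frac{(|w-o|^2-1)^2}{|x-o|^4}.
\end{equation}
The choice $\chi=\min\{R^2/\sigma^2,1\}$ gives
\begin{equation}\label{eq:LYscale}
 4(1-\sigma)\frac{|\Sigma\cap B_\sigma(o)|}{\sigma^2}
 +\int_{\Sigma\setminus B_\sigma(o)}\frac{(|w-o|^2-1)^2}{|x-o|^4}\le|\Sigma|.
\end{equation}

Every surface has a \emph{winding function} $\omega$. This is an integer-valued
function of locally bounded variation on $\R^3$, unique up to a constant, with
$D\omega(U)=\int_{\Sigma\cap U}N$ for bounded Borel sets $U$. It is locally
constant off the surface, and it increases by one when a single sheet is crossed
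in the direction of $N$. We measure the average normal by
\[
 m(\Sigma,r)=\frac1{\pi r^2}\Bigl|\int_{\Sigma\cap B_r}N\Bigr|.
\]

\subsection{Limits and cones}

Let $\Sigma_j$ be surfaces with bounded mean curvatures $H_j$ and locally bounded
areas. We use the following results; see also \cite{Simon83}.
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item\label{F1} A subsequence converges to an integral varifold $V$ with bounded
mean curvature \cite{Allard}, and the supports converge locally in the Hausdorff
sense. The density $\Theta$ is upper semicontinuous, also along the sequence.
After adding integers, the winding functions converge in $L^1_{\rm loc}$ to an
integer-valued function $\omega$, and $D\omega_j\rightharpoonup D\omega$.
\item\label{F2} Near a point where $\Theta(V,\cdot)=1$, the surface $\Sigma_j$
is a single graph for large $j$, and the convergence is smooth \cite{Allard}.
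\item\label{F3} At $\mathcal H^2$-almost every point, the multiplicity of $V$
and the jump of $\omega$ have the same parity \cite{White}.
\item\label{F4} A stationary integral $1$-varifold in $\Sph^2$ is a finite
network of geodesic arcs with integer multiplicities. At each vertex the
outgoing unit tangents, counted with multiplicity, sum to zero \cite{AA}.
\end{enumerate}
Convergence of surfaces always means convergence as in \ref{F1}.

\begin{lemma}\label{lem:cones}
Let $H_j\to0$ and let $\Sigma_j$ converge to a nonzero cone $\mathbf C$ with
vertex $0$ and $\Theta(\mathbf C,0)\le2$. Then $m(\Sigma_j,r)$ converges to a
constant $m$, locally uniformly in $r>0$, and one of the following holds.
\begin{enumerate}[label=\textup{(\alph*)}]
\item $\mathbf C$ is a plane of multiplicity one, and $m=1$.
\item $\mathbf C$ is a plane of multiplicity two, and $\omega$ jumps across it by
$m\in\{0,2\}$.
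\item $\mathbf C$ is the sum of two distinct planes, $\omega$ takes two values,
and $m=0$.
\item $\mathbf C=P_1+P_2$ for two distinct planes with unit normals $n_1,n_2$,
and up to a constant $\omega=\mathbf 1_{\{x\cdot n_1>0\}}+\mathbf 1_{\{x\cdot n_2>0\}}$.
In this case $m=|n_1+n_2|$.
\end{enumerate}
\end{lemma}

We call case (d) a \emph{coherent crossing}, and $P_1\cap P_2$ its axis.

\begin{proof}
The link of $\mathbf C$ is a network as in \ref{F4}, of length at most $4\pi$.
The density of $\mathbf C$ is at most two everywhere, so at most four arcs,
counted with multiplicity, leave each vertex. Suppose that exactly three do.
They are then distinct and of multiplicity one. By \ref{F2}, a small circle
around the corresponding ray crosses $\Sigma_j$ exactly three times. This is
impossible, since $\omega_j$ changes by $\pm1$ at each crossing. Two or four
coplanar unit vectors with zero sum split into opposite pairs. Hence the link is
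a sum of great circles, and there are at most two of them.

The function $\omega$ is constant on each component of the complement of
$\spt\mathbf C$. Since $\mathbf C$ gives no mass to spheres,
$m(\Sigma_j,r)\to m=|D\omega(B_1)|/\pi$ locally uniformly. If the support is a
plane, we obtain (a) or (b) from \ref{F2} and \ref{F3}. Otherwise the values of
$\omega$ on adjacent wedges differ by one. Up to a constant they are, in cyclic
order, $0,1,0,1$ or $0,1,2,1$. In the first case $\omega$ is even, so
$D\omega(B_1)=0$. The second case is (d).
\end{proof}

\section{Local regularity at points of density two}\label{sec:crossing}

In Lemmas~\ref{lem:double} and~\ref{lem:decay}, which adapt the method of
\cite{Simon93b}, the constants $c,C>0$ depend only on the angle between $P_1$ and
$P_2$ unless stated otherwise. We often omit the index $j$.

\subsection{An estimate at a double point}

\begin{lemma}\label{lem:double}
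Let $H_j\to0$ and let $\Sigma_j$ converge to the sum of two distinct planes
$P_1,P_2$ through $0$. Suppose that $0$ is a double point of each $\Sigma_j$.
Let $Q_{i,j}\to P_i$ be planes through $0$, let $e_j$ be a unit vector in
$Q_{1,j}\cap Q_{2,j}$, and put $d_j=\dist(\cdot,Q_{1,j}\cup Q_{2,j})$. Then for
large $j$,
\[
 \int_{\Sigma_j\cap B_{1/8}}\Bigl((N\cdot e_j)^2+\frac{d_j^2}{|x|^3}\Bigr)\le CE_j,
 \qquad\text{where } E_j=\int_{\Sigma_j\cap B_1}d_j^2+|H_j|.
\]
\end{lemma}

\begin{proof}
Let $\nu_i$ be a unit normal of $Q_i$ and set
\[
 h_i=x\cdot\nu_i,\qquad t=x\cdot e,\qquad \hat x=x-te,\qquad \varrho=|\hat x|.
\]
At a given point let $Q_i$ be the nearer plane and $Q_{i'}$ the other one. Then
$d=|h_i|$ and $c\varrho\le|h_{i'}|\le\varrho$. Let
$\tau=|\nabla^\Sigma h_i|=\sqrt{1-(N\cdot\nu_i)^2}$ be the tilt relative to the
nearer plane.

\smallskip\noindent\textit{Step 1: A weighted bound for the tilt.}
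On $\Sigma\cap B_1$, the function $\phi=h_1h_2$ satisfies
\[
 |\phi|\le\varrho d,\qquad |\nabla^\Sigma\phi|\ge c\varrho\tau-d,\qquad
 |\Delta\phi|\le2\tau+C|H|.
\]
Let $\zeta$ be a cutoff supported in $B_1$ and equal to one on $B_{9/10}$.
Integration by parts gives
\[
 \int\zeta^2|\nabla^\Sigma\phi|^2
 \le4\int\phi^2|\nabla\zeta|^2+2\int\zeta^2|\phi\,\Delta\phi|
 \le CE+4\int\zeta^2d\,\varrho\tau.
\]
By Young's inequality, $\int\zeta^2\varrho^2\tau^2\le CE$. Since
$|\hat x\cdot N|\le d+\varrho\tau$, we obtain
\begin{equation}\label{eq:tilt}
 \int_{\Sigma\cap B_{9/10}}\bigl(\varrho^2\tau^2+(\hat x\cdot N)^2\bigr)\le CE.
\end{equation}

\smallskip\noindent\textit{Step 2: Comparison of the mass with that of the planes.}
Fix a smooth radial function $g\ge0$ that is supported in $B_{1/2}$, positive on
$\overline B_{1/4}$, and normalized by $\int_0^\infty sg(s)\,ds=1$. Apply
\eqref{eq:mono} at $0$ with $\chi(R)=\int_R^\infty sg(s)\,ds$. As $k\ge2$, this
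gives
\begin{equation}\label{eq:masslower}
 \int_\Sigma\chi\,\frac{(x\cdot N)^2}{|x|^4}\le\int_\Sigma g-4\pi+CH^2.
\end{equation}

Let $\beta(\varrho)$ be a cutoff equal to one for $\varrho\le1/2$ and to zero for
$\varrho\ge2/3$, and put
\[
 F=\beta(\varrho)\int_0^1g(s\hat x+te)\,ds.
\]
This is a smooth nonnegative function on $\R^3$ that depends only on
$(\varrho,t)$. It is supported in $B_{9/10}$ and positive on $\overline B_{1/4}$.
Rotational symmetry gives $|F_\varrho|\le C\varrho$, and nonnegativity together
with the bound on $F_{tt}$ gives $F_t^2\le CF$. Moreover,
$(\varrho F)_\varrho=g-b$ for a smooth function $b(\varrho,t)$ supported in
$\{1/2\le\varrho\le2/3,\ |t|\le1/2\}$. A direct computation yields
\[
 \diver_\Sigma(F\hat x)=g-b+F(N\cdot e)^2-\frac{F_\varrho}{\varrho}(\hat x\cdot N)^2
 -F_t(N\cdot e)(\hat x\cdot N).
\]
By \eqref{eq:first}, \eqref{eq:tilt} and Young's inequality,
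\begin{equation}\label{eq:massupper}
 \int_\Sigma g+\frac12\int_\Sigma F(N\cdot e)^2\le\int_\Sigma b+CE.
\end{equation}

On each half-plane bounded by $\R e$, the function $(\varrho F)_\varrho$ has
integral zero, so $b$ has integral $\pi$. By \ref{F2}, near the support of $b$
the surface consists of four graphs of functions $u$ over the half-planes of
$Q_1$ and $Q_2$, with $|u|=d$ and $|\nabla u|\le2\tau\le C\varrho\tau$. If $\ell$
is the distance from $\R e$ within a half-plane, then
$\varrho=\sqrt{\ell^2+u^2}$ on the graph, and the area element is
$\sqrt{1+|\nabla u|^2}$. Thus \eqref{eq:tilt} gives $\int_\Sigma b\le4\pi+CE$.
Combining this with \eqref{eq:masslower} and \eqref{eq:massupper}, we find
\begin{equation}\label{eq:radial}
 \int_{\Sigma\cap B_{1/4}}\Bigl(\frac{(x\cdot N)^2}{|x|^4}+(N\cdot e)^2\Bigr)\le CE.
\end{equation}

\smallskip\noindent\textit{Step 3: A Hardy inequality.}
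The function $\tilde d=h_1h_2/\varrho$ is Lipschitz and homogeneous of degree
one, and $cd\le|\tilde d|\le d$. Hence $f=\tilde d^2|x|^{-3}$ is homogeneous of
degree $-1$, and $|\nabla f|\le C|\tilde d||x|^{-3}$. It follows that
\[
 \diver_\Sigma(fx)=f-(x\cdot N)(N\cdot\nabla f)\ge\frac f2-C\frac{(x\cdot N)^2}{|x|^3}.
\]
Multiply $fx$ by a cutoff supported in $B_{1/4}$ and equal to one on $B_{1/8}$,
and apply \eqref{eq:first}. The field is bounded, so there is no contribution
from the origin. By \eqref{eq:radial} we get
$\int_{\Sigma\cap B_{1/8}}f\le CE$, which completes the proof.
\end{proof}

\subsection{Decay near a coherent crossing}

\begin{lemma}\label{lem:decay}
There are absolute constants $\theta\in(0,1/8]$ and $C_0$ with the following
property. Let $\Sigma_j$ converge to a coherent crossing $P_1+P_2$, and let
$Q_{i,j}\to P_i$ be affine planes with unit normals $\nu_{i,j}$. Suppose that
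\[
 \int_{\Sigma_j\cap B_1}\dist(x,Q_{1,j}\cup Q_{2,j})^2+|H_j|\le\eps_j^2,
 \qquad 0<\eps_j\to0.
\]
Then, along a subsequence, there are affine planes $Q'_{i,j}$ with unit normals
$\nu'_{i,j}$ such that
\[
 |\nu'_{i,j}-\nu_{i,j}|\le C_0\eps_j,\qquad
 \theta^{-4}\int_{\Sigma_j\cap B_\theta}\dist(x,Q'_{1,j}\cup Q'_{2,j})^2\le\frac{\eps_j^2}8.
\]
\end{lemma}

\begin{proof}
Changing signs if necessary, assume that $\nu_{i,j}\to n_i$. Let $h_i$ be the
signed distance from $Q_i$, let $d=\min_i|h_i|$, and let $e$ be the direction of
the line $Q_1\cap Q_2$. Write $\Gamma=P_1\cap P_2$ for the axis and $T_\sigma$
for its $\sigma$-neighborhood. For fixed $\sigma$ and large $j$ we have
$|\Sigma_j\cap T_\sigma\cap B_1|\le C\sigma$.

\smallskip\noindent\textit{Step 1: Every point $y\in\Gamma$ is a limit of double points.}
Otherwise, along a subsequence, $\Sigma_j$ is embedded in a fixed ball $B$
centered at $y$. Normalize the winding functions so that $\omega$ takes the
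values $0,1,2,1$ on the four wedges. The value of $\omega_j$ on the side to which
$N$ points is locally constant on $\Sigma_j\cap B$. Let $\Sigma_j'$ be the union
of the components on which this value is $2$. Then \eqref{eq:first} holds on
$\Sigma_j'$, without boundary term, for fields supported in $B$. By \ref{F2} and
the area bound near $\Gamma$, the surfaces $\Sigma_j'$ converge in $B$ to the
boundary of the wedge $\{\omega=2\}$. This boundary is therefore stationary,
which is false because the angle of the wedge is less than $\pi$.

\smallskip\noindent\textit{Step 2: No concentration along the axis.}
Fix $y\in\Gamma\cap\overline B_{1/4}$ and double points $o_j\to y$. Put
$\xi=(h_1(o_j),h_2(o_j))$ and $d^*=\min_i|h_i-\xi_i|$. Then $\xi\to0$ and
$|d^*-d|\le|\xi|$. Apply Lemma~\ref{lem:double} to $2(\Sigma_j-o_j)$ and the
planes through $0$ parallel to $Q_1,Q_2$. For $\sigma\le1/16$ and large $j$ we
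obtain
\begin{equation}\label{eq:shifted}
 \int_{\Sigma_j\cap B_{1/16}(o_j)}(N\cdot e)^2
 +\sigma^{-3}\int_{\Sigma_j\cap B_\sigma(o_j)}(d^*)^2\le C(\eps^2+|\xi|^2).
\end{equation}
Fix $\sigma$ and $i$. By \ref{F2}, for large $j$ there is a part of
$\Sigma_j\cap B_\sigma(o_j)$ of area at least $\sigma^2$ on which $d=|h_i|$ and
$d^*=|h_i-\xi_i|$. Hence
\[
 \sigma^2\xi_i^2\le2\eps^2+C\sigma^3(\eps^2+|\xi|^2).
\]
Choosing $\sigma$ small once gives $|\xi|\le C\eps$. Returning to
\eqref{eq:shifted}, we find
$\int_{\Sigma_j\cap B_\sigma(o_j)}d^2\le C\sigma^2\eps^2$ for every fixed
$\sigma\le1/16$ and large $j$. Now use $O(1/\sigma)$ equally spaced points $y$.
For each $\sigma\le1/32$ and large $j$, this gives
\begin{equation}\label{eq:noconc}
 \int_{\Sigma_j\cap T_\sigma\cap B_{1/4}}d^2\le C\sigma\eps^2,\qquad
 \int_{\Sigma_j\cap T_{1/32}\cap B_{1/4}}(N\cdot e)^2\le C\eps^2.
\end{equation}

\smallskip\noindent\textit{Step 3: The linearized limit is continuous.}
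Identify $Q_{i,j}$ with $P_i$ by isometries that tend to the identity and carry
$Q_{1,j}\cap Q_{2,j}$ to $\Gamma$. Use Cartesian coordinates $(\ell,t)$ on these
planes, with $\ell=0$ on the common line and the same coordinate $t$ along it.
Away from $\Gamma$, the surface $\Sigma_j$ consists of the graphs of functions
$u_{i,j}$ over $Q_{i,j}$, which tend smoothly to zero. Since $|H_j|\le\eps_j^2$,
interior elliptic estimates show that, along a subsequence, $u_{i,j}/\eps_j$
converges locally smoothly to a harmonic function $u_i$ on
$(P_i\cap B_1)\setminus\Gamma$, with $\int u_i^2\le1$.

For $y\in\Gamma\cap\overline B_{1/4}$, let $\alpha_i(y)$ be a limit point of
$\xi_i/\eps$. By \eqref{eq:shifted},
\[
 \int_{P_i\cap B_\sigma(y)}|u_i-\alpha_i(y)|^2\le C\sigma^3
 \qquad\text{for }\sigma\le1/16.
\]
Comparing overlapping discs gives $|\alpha_i(y)-\alpha_i(y')|\le C|y-y'|^{1/2}$
for nearby $y,y'$. The mean value property gives
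$|u_i-\alpha_i(y)|\le C|\ell|^{1/2}$ at points near $\Gamma$ whose projection to
$\Gamma$ is $y$. Thus $u_i$ extends continuously to the disc $P_i\cap B_{1/4}$.

\smallskip\noindent\textit{Step 4: The linearized limit is harmonic.}
Let $\zeta(\ell,t)$ be a test function on this disc that is even in $\ell$ and
independent of $\ell$ for small $|\ell|$. In this step the constants may depend
on $\zeta$. Extend $\zeta$ to $\R^3$ by rotation about $Q_1\cap Q_2$. Applying
\eqref{eq:first} to $\zeta$ times a constant vector gives
\[
 \int_{\Sigma_j}\nabla^\Sigma\zeta=O(\eps^2).
\]
We examine the component of this identity orthogonal to $e$. For small fixed
$\sigma$, split the surface into the graphs over $\{|\ell|>\sigma\}$ and a
remainder in $T_{2\sigma}$. On the remainder,
$\nabla^\Sigma\zeta=\zeta_t(e-(N\cdot e)N)$. Its contribution is at most
$C\sigma^{1/2}\eps$ by \eqref{eq:noconc}. The graph over $Q_i$ contributes
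\[
 \int_{\{|\ell|>\sigma\}}\bigl(\nabla\zeta+(\nabla\zeta\cdot\nabla u_{i,j})\nu_i\bigr)\,d\ell\,dt
 +O_\sigma(\eps^2),
\]
where the gradients are taken in $Q_i$. The integral of $\nabla\zeta$ has no
component orthogonal to $e$, because $\zeta_\ell$ is odd. Dividing by $\eps$ and
letting $j\to\infty$, we get
\[
 \Bigl|\sum_{i=1}^2n_i\int_{\{|\ell|>\sigma\}}\nabla\zeta\cdot\nabla u_i\Bigr|\le C\sigma^{1/2}.
\]
Integrate by parts, using $\zeta_\ell=0$ on $\{|\ell|=\sigma\}$, and let
$\sigma\to0$. Since $n_1$ and $n_2$ are linearly independent,
$\int_{P_i}u_i\Delta\zeta=0$ for $i=1,2$.

The same identity holds for every test function $\zeta$ that is even in $\ell$.
Indeed, let $\gamma$ be an even cutoff equal to one near $0$. The functions
$\zeta+\gamma(\ell/\sigma)(\zeta(0,t)-\zeta)$ are admissible for small $\sigma$,
have uniformly bounded second derivatives, and differ from $\zeta$ on a set of
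area $O(\sigma)$. Hence the even part of $u_i$ is harmonic. The odd part is
continuous and vanishes on $\Gamma$, so it is harmonic by reflection. Thus $u_i$
is harmonic on $P_i\cap B_{1/4}$.

\smallskip\noindent\textit{Step 5: The new planes.}
Let $l_i$ be the first-order Taylor polynomial of $u_i$ at $0$. Since
$\int u_i^2\le1$, there is an absolute constant $C_0$ such that
$|l_i(0)|+|\nabla l_i|\le C_0$ and $|u_i-l_i|\le C_0|x|^2$ on $P_i\cap B_{1/8}$.
Let $Q'_{i,j}$ be the graph of $\eps_jl_i$ over $Q_{i,j}$, and let $d'$ be the
distance from $Q_1'\cup Q_2'$. The bound on the normals holds, and
$d'\le d+C_0\eps$ on $B_{1/4}$. Use \eqref{eq:noconc} inside $T_\sigma$ and smooth
convergence outside it, and let $\sigma\to0$. For $\theta\le1/8$ this gives
\[
 \limsup_{j\to\infty}\eps_j^{-2}\int_{\Sigma_j\cap B_\theta}(d')^2
 \le\sum_{i=1}^2\int_{P_i\cap B_\theta}|u_i-l_i|^2\le2\pi C_0^2\theta^6.
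\]
It suffices to choose $\theta$ with $2\pi C_0^2\theta^2<1/8$.
\end{proof}

\subsection{A curvature bound}

\begin{proposition}\label{prop:curvature}
Let $\Sigma_j$ be surfaces with $|H_j|\le1$ that converge to $V$, with limiting
winding function $\omega$. Suppose that $o\in\R^3$ satisfies
\[
 \Theta(V,o)=2,\qquad \mu:=\lim_{r\to0}\frac{|D\omega(B_r(o))|}{\pi r^2}>0.
\]
Then $|A|(p_j)$ is bounded for every sequence $p_j\in\Sigma_j$ with
$x(p_j)\to o$.
\end{proposition}

\begin{proof}
Suppose that $|A|(p_j)\to\infty$ along a subsequence. Put
$\delta_j=|A|(p_j)^{-1/2}$, and replace $p_j$ by a maximum point of
$(\delta_j-|x-x(p_j)|)|A|$. For the new points we still have $x(p_j)\to o$, and
$\lambda_j=1/|A|(p_j)\to0$. After translations we may assume that $x(p_j)=o=0$.
For each fixed $R$ and large $j$, we then have $|A|\le2/\lambda_j$ on
$\Sigma_j\cap B_{R\lambda_j}$. By monotonicity,
\begin{equation}\label{eq:ratio}
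 \limsup_{j\to\infty}\frac{|\Sigma_j\cap B_{r_j}|}{\pi r_j^2}\le2
 \qquad\text{whenever }r_j\to0.
\end{equation}

\smallskip\noindent\textit{Step 1: The curvature scale.}
A subsequence of $\lambda_j^{-1}\Sigma_j$ converges smoothly to a properly
immersed minimal surface $M$ that is not flat. By \eqref{eq:ratio}, its density
at infinity is at most two. If $M$ had a double point, monotonicity would make
it a cone, and hence flat. Each component of $M$ has density at least one at
infinity, with equality only for a plane. Thus $M$ is embedded and connected,
and its winding function takes only two values. In Lemma~\ref{lem:cones}, a
tangent cone of $M$ at infinity is therefore of type (b) with $m=0$, or of type
(c). Consequently,
\begin{equation}\label{eq:Minfty}
 \frac{|M\cap B_R|}{\pi R^2}\to2,\qquad m(M,R)\to0\qquad\text{as }R\to\infty.
\end{equation}
From \eqref{eq:ratio}, \eqref{eq:Minfty} and monotonicity we obtain the following
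statement.
\begin{itemize}
\item[$(*)$] If $r_j\to0$ and $r_j/\lambda_j\to\infty$, then every subsequential
limit of $r_j^{-1}\Sigma_j$ has area ratio two in all balls $B_r$. It is
therefore a cone of density two.
\end{itemize}

\smallskip\noindent\textit{Step 2: An intermediate scale.}
By \eqref{eq:Minfty} and the definition of $\mu$, there are radii $s_j<t_j\to0$
such that
\[
 s_j/\lambda_j\to\infty,\qquad m(\Sigma_j,s_j)\to0,\qquad m(\Sigma_j,t_j)\to\mu.
\]
The function $m(\Sigma_j,\cdot)$ is continuous on $(0,1)$, because a surface with
$|H|\le1$ meets a sphere of radius less than one in a set of area zero. Put
$\mu_0=\frac12\min\{\mu,1\}$ and choose $r_j\in(s_j,t_j)$ with
$m(\Sigma_j,r_j)=\mu_0$. By $(*)$ and Lemma~\ref{lem:cones}, a subsequence of
$r_j^{-1}\Sigma_j$ converges to a coherent crossing $P_1+P_2$ with
$|n_1+n_2|=\mu_0$. Note that $|n_1-n_2|>1$.

\smallskip\noindent\textit{Step 3: The crossing persists down to the scale $s_j$.}
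Set $\Sigma_j^k=(\theta^kr_j)^{-1}\Sigma_j$ and
\[
 \eps_j^2=\int_{\Sigma_j^0\cap B_1}\dist(x,P_1\cup P_2)^2+r_j,
\]
so that $\eps_j\to0$. Let $K_j$ be the least integer with
$\theta^{K_j}r_j\le s_j$. Say that $k$ is \emph{good for $j$} if
$|m(\Sigma_j^k,1)-\mu_0|\le\mu_0/2$ and there are affine planes $Q_1,Q_2$ with
unit normals $\nu_1,\nu_2$ such that
\[
 |\nu_i-n_i|\le2C_0(1-2^{-k})\eps_j,\qquad
 \int_{\Sigma_j^k\cap B_1}\dist(x,Q_1\cup Q_2)^2+\theta^kr_j\le4^{-k}\eps_j^2.
\]
The index $0$ is good.

Suppose that $k_j\le K_j$ is good for $j$ along a subsequence. By $(*)$, the
surfaces $\Sigma_j^{k_j}$ subconverge to a cone of density two with $0<m<1$. By
Lemma~\ref{lem:cones} it is a coherent crossing. Its support in $B_1$ lies in the
limit of the sets $Q_1\cup Q_2$, which consists of at most two planes, parallel
to $P_1$ and $P_2$ respectively. Hence the cone is $P_1+P_2$, and $Q_i\to P_i$.
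Its value of $m$ is one of $|n_1\pm n_2|$ and is less than one, so
\begin{equation}\label{eq:persist}
 m(\Sigma_j^{k_j},r)\to\mu_0\qquad\text{locally uniformly in }r>0.
\end{equation}
Apply Lemma~\ref{lem:decay} with $2^{-k_j}\eps_j$ in place of $\eps_j$. Together
with \eqref{eq:persist} and $\theta\le1/8$, it shows that $k_j+1$ is good for $j$
along a further subsequence.

It follows that, for all large $j$, every $k\le K_j$ is good. Otherwise we could
take for $k_j+1$ the first index that is not good. In particular,
\eqref{eq:persist} holds along a subsequence with $k_j=K_j$. Since
$s_j/(\theta^{K_j}r_j)\in[1,1/\theta)$, this gives $m(\Sigma_j,s_j)\to\mu_0>0$,
contrary to the choice of $s_j$.
\end{proof}

\begin{remark}
Shrinking catenoids and Scherk towers show that the condition $\mu>0$ is needed.
The proposition also fails at density three: shrinking Enneper surfaces converge
to a plane of multiplicity three, with $\mu=3$.
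\end{remark}

\section{Rigidity of two tangent spheres}\label{sec:tangent}

In this section $H=1$. A prime denotes the projection to the horizontal plane
$e_3^\perp$, and we write
\[
 x=(x',z),\qquad r=|x'|,\qquad n=\sqrt{1-r^2},\qquad w'=x'+N'.
\]
Thus $w'=0$ on every unit sphere centered on the vertical axis. On the lower half
of $S(ae_3)$ and on the upper half of $S(-ae_3)$, we also have $zN_3=(a-n)n$.

\subsection{A divergence identity}

For $a\in[1/2,1]$, define on $\{r<1\}$
\[
 \psi=\frac{n+a}{a^2n^2},\qquad
 X=\frac{x'}{n(1+n)}+\psi z\,e_3,\qquad
 Z=-\psi z\;e_3\times x,
\]
and set
\[
 L=\diver_\Sigma X+(2X+\curl Z)\cdot N.
\]
By \eqref{eq:first} and Stokes' theorem, every compact domain $\Omega$ of a
surface in $\{r<1\}$ satisfies
\begin{equation}\label{eq:boundary}
 \int_\Omega L=\int_{\partial\Omega}\bigl(X\cdot\eta+Z\cdot(N\times\eta)\bigr).
\end{equation}

\begin{lemma}\label{lem:identity}
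Let $G$ be the derivative of the planar field $X'=x'/(n(1+n))$, a symmetric
$2\times2$ matrix. Then $0\le G\le n^{-3}\,\mathrm{Id}$, and
\begin{equation}\label{eq:identity}
 L=1+\psi|w'|^2-w'\cdot Gw'-\bigl(zN_3-(a-n)n\bigr)\nabla\psi\cdot w'.
\end{equation}
\end{lemma}

\begin{proof}
Write $X'=\xi(r)x'/r$. Since $r^2=(1-n)(1+n)$, we have $r\xi=n^{-1}-1$ and
$\partial_r(r\xi)=rn^{-3}$. Therefore
\[
 \tr G=n^{-3},\qquad Gx'+X'=n^{-3}x',\qquad X'\cdot x'=n^{-1}-1.
\]
One eigenvalue of $G$ is $1/(n(1+n))\in(0,n^{-3})$, which gives the bounds on
$G$. Substituting $N'=w'-x'$, we see that the contribution of $X'$ to $L$ is
\begin{align}
 \tr G-N'\cdot GN'+2X'\cdot N'
 &=n^{-3}-r^2n^{-3}-(n^{-1}-1)+2n^{-3}x'\cdot w'-w'\cdot Gw'\notag\\
 &=1+2n^{-3}x'\cdot w'-w'\cdot Gw'.\label{eq:horizontal}
\end{align}
For the remaining terms we use
\[
 \diver_\Sigma(\psi ze_3)=\psi|N'|^2-zN_3\nabla\psi\cdot N',\qquad
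 \curl Z=\psi x'-z(2\psi+x'\cdot\nabla\psi)e_3.
\]
Their contribution to $L$, including the term $2\psi zN_3$, is
\begin{equation}\label{eq:vertical}
 \psi N'\cdot w'-zN_3\nabla\psi\cdot w'=\psi|w'|^2-(\psi x'+zN_3\nabla\psi)\cdot w'.
\end{equation}
Finally, $\nabla n=-x'/n$ and $(n-a)\psi=a^{-2}-n^{-2}$, so that
\[
 \psi x'+(a-n)n\nabla\psi=\partial_n\bigl((n-a)\psi\bigr)x'=2n^{-3}x'.
\]
Adding \eqref{eq:horizontal} and \eqref{eq:vertical} now gives
\eqref{eq:identity}.
\end{proof}

For a suitable choice of $a$, the last term in \eqref{eq:identity} is controlled
by the remainder in \eqref{eq:LY}.

\begin{lemma}\label{lem:coercive}
There is an absolute constant $\rho\in(0,1/4]$ with the following property. Let
$o=(o',0)$ with $|o'|\le1/2$, and take $a=\sqrt{1-|o'|^2}$. Then at all points
with $r\le\rho$ and $|z|\le1/4$,
\[
 L\ge1+\frac12|w'|^2-\frac14\bigl(|w-o|^2-1\bigr)^2.
\]
\end{lemma}

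\begin{proof}
Put $s=|w-o|^2-1=w_3^2-a^2+|w'|^2-2w'\cdot o'$. Assume that $r\le1/4$ and
$|z|\le1/4$. We claim that
\begin{equation}\label{eq:height}
 |zN_3-(a-n)n|\le C(|w'|+|s|)
\end{equation}
with an absolute constant. This is clear when $|w'|\ge1/4$. Otherwise
$|N'|\le1/2$, so $|N_3|>|z|$, and $w_3=z+N_3$ has the sign of $N_3$. Hence
$zN_3=(|w_3|-|N_3|)|N_3|$. The claim now follows from
\[
 |w_3^2-a^2|\le|s|+C|w'|,\qquad |N_3^2-n^2|=\bigl||N'|^2-r^2\bigr|\le C|w'|,
\]
because $a,n\ge1/2$.

For $r\le1/4$ we also have $\psi\ge2$, $n^{-3}\le5/4$ and $|\nabla\psi|\le Cr$.
Thus \eqref{eq:identity} and \eqref{eq:height} give
$L\ge1+\frac34|w'|^2-Cr(|w'|^2+s^2)$. Choose $\rho$ with $C\rho\le1/4$.
\end{proof}

\subsection{Exclusion of necks}

\begin{proposition}\label{prop:tangent}
There is no sequence of closed connected surfaces $\Sigma_j$ with $H=1$, each
having a double point at $0$, that converges to $S(e_3)+S(-e_3)$.
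\end{proposition}

\begin{proof}
Suppose that such a sequence exists. By connectedness and \ref{F1} it stays in a
bounded set. By \ref{F2} the convergence is smooth, with one sheet, away from
$0$. All constants below are independent of $j$.

\smallskip\noindent\textit{Step 1: Normalization.}
Choose $p_j^\pm\in\Sigma_j$ with $x(p_j^\pm)\to\pm2e_3$, and put
$c_j^\pm=w(p_j^\pm)$. Then $c_j^\pm\to\pm e_3$, and $S(c_j^\pm)$ is tangent to
$\Sigma_j$ at $p_j^\pm$. After rigid motions tending to the identity, we may
assume that both points $c_j^\pm$ lie on the vertical axis and that the double
point is $o_j=(o_j',0)\to0$. We use the fields $X$ and $Z$ with
$a=\sqrt{1-|o_j'|^2}$.

Away from $0$, the surface consists of two radial graphs
\[
 x=c_j^\pm+\bigl(1+u_j^\pm(q)\bigr)q,\qquad q\in\Sph^2.
\]
The domains of $u_j^\pm$ exhaust $\Sph^2\setminus\{\mp e_3\}$, and $u_j^\pm\to0$
smoothly on compact subsets. By the choice of $c_j^\pm$,
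\begin{equation}\label{eq:jet}
 u_j^\pm(q_j^\pm)=0,\qquad\nabla u_j^\pm(q_j^\pm)=0
 \qquad\text{at points }q_j^\pm\to\pm e_3.
\end{equation}
With $\rho$ from Lemma~\ref{lem:coercive}, set
\[
 K^\pm=\bigl\{q\in\Sph^2:\pm q_3\ge-\sqrt{1-\rho^2/4}\bigr\},\qquad
 \eps_j=\max_\pm\|u_j^\pm\|_{C^2(K^\pm)}.
\]
Then $\eps_j\to0$. Also $\eps_j>0$: otherwise $\Sigma_j$, being connected and
real analytic, would be a round sphere and would have no double point.

\smallskip\noindent\textit{Step 2: The inner region.}
Let $\Omega_j=\Sigma_j\cap\{r\le\rho,\ |z|\le1/4\}$. For large $j$, its boundary
consists of two curves on the cylinder $\{r=\rho\}$. The closure of its
complement consists of two discs $D_j^\pm$, contained in the graphs over $K^\pm$.
For such a disc $D$, define
\[
 \cB(D)=|D|+\int_{\partial D}\bigl(X\cdot\eta+Z\cdot(N\times\eta)\bigr),
\]
where $\eta$ is the conormal pointing into $D$. Put
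\[
 \delta_j=|\Sigma_j|-8\pi,\qquad E_j=\int_{\Omega_j}|w'|^2.
\]
Since $o_j$ is a double point and $|x-o_j|\le1$ on $\Omega_j$, identity
\eqref{eq:LY} gives
\[
 \delta_j\ge\int_{\Omega_j}\bigl(|w-o_j|^2-1\bigr)^2\ge0.
\]
By \eqref{eq:boundary} and Lemma~\ref{lem:coercive},
\begin{equation}\label{eq:inner}
 \cB(D_j^+)+\cB(D_j^-)=|\Sigma_j|+\int_{\Omega_j}(L-1)\ge8\pi+\frac34\delta_j+\frac12E_j.
\end{equation}
No information on the topology of $\Omega_j$ has been used.

\smallskip\noindent\textit{Step 3: The outer discs.}
We show that $|\cB(D_j^\pm)-4\pi|\le C\eps_j^2$. The two signs are treated in the
same way, so consider the upper disc. For small $u\in C^2(K^+)$, let $\cB(u)$ be
the value of $\cB$ on the corresponding disc in the radial graph of $u$ over
$S(c_j^+)$. Its boundary is the curve $(1+u(q))|q'|=\rho$ in the southern
hemisphere, which lies within $C\|u\|_{C^1}$ of the circle $|q'|=\rho$ in the
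$C^1$ sense. The integrands in $\cB$ are smooth functions of $q$, $u$ and
$\nabla u$. Taylor expansion therefore gives
\[
 \cB(u)=\cB(0)+\Lambda(u)+O\bigl(\|u\|_{C^2(K^+)}^2\bigr),
\]
where $\Lambda$ is linear and $|\Lambda(u)|\le C\|u\|_{C^1(K^+)}$. The functional
$\Lambda$ is invariant under rotations about the vertical axis.

Suppose that the graph is part of a unit sphere centered on that axis. Then
$w'=0$, so $L=1$ on the cap that completes the disc to the sphere. By
\eqref{eq:boundary}, $\cB(u)=4\pi$. Vertical translations of $S(c_j^+)$ by $t$
correspond to $u=tq_3+O(t^2)$. Hence
\[
 \cB(0)=4\pi,\qquad\Lambda(q_3)=0.
\]

Let $\bar u$ be the average of $u_j^+$ over rotations about the vertical axis,
and put $v=\bar u-\bar u(e_3)q_3$. The equation $H=1$ gives
$|(\Delta_{\Sph^2}+2)u_j^+|\le C\eps_j^2$ on $K^+$. So
$f=(\Delta_{\Sph^2}+2)v$ satisfies the same bound. In terms of the polar angle
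$\vartheta$ from $e_3$,
\[
 v(0)=0,\qquad
 \sin\vartheta\,\partial_\vartheta v=\int_0^\vartheta(f-2v)\sin\varphi\,d\varphi.
\]
Gronwall's inequality yields $\|v\|_{C^1(K^+)}\le C\eps_j^2$. Thus
$\Lambda(u_j^+)=\Lambda(\bar u)=\Lambda(v)=O(\eps_j^2)$, which proves the claim.
Since $\delta_j\ge0$, we conclude from \eqref{eq:inner} that
\begin{equation}\label{eq:Ebound}
 E_j\le C\eps_j^2.
\end{equation}

\smallskip\noindent\textit{Step 4: A Jacobi field on the whole sphere.}
After a reflection and passage to a subsequence, assume that
$\eps_j=\|u_j^+\|_{C^2(K^+)}$. Fix $\sigma\in(0,\rho)$. For large $j$, the upper
sheet over the annulus $\{\sigma\le r\le\rho\}$ is a vertical graph
\[
 z=c_j^+\cdot e_3-n+v_j(x'),
\]
with $v_j\to0$ smoothly. Put $\Phi(y)=y/\sqrt{1+|y|^2}$ for $y\in\R^2$. On this
sheet,
\[
 w'=\Phi(-\nabla n)-\Phi(-\nabla n+\nabla v_j).
\]
Hence $|\nabla v_j|\le2|w'|$ for large $j$, and \eqref{eq:Ebound} gives
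\begin{equation}\label{eq:dirichlet}
 \int_{\{\sigma\le r\le\rho\}}|\nabla v_j|^2\,dx'\le C\eps_j^2,
\end{equation}
with $C$ independent of $\sigma$.

We have $|v_j|\le C\eps_j$ on $\{r=\rho\}$, and $|u_j^+|\le|v_j|$ at
corresponding points. By \eqref{eq:dirichlet}, the functions $u_j^+/\eps_j$ are
therefore bounded in $L^2_{\rm loc}(\Sph^2\setminus\{-e_3\})$. They solve linear
elliptic equations whose coefficients converge locally smoothly to those of
$\Delta_{\Sph^2}+2$. A subsequence thus converges locally smoothly to a function
$u$ with
\[
 (\Delta_{\Sph^2}+2)u=0\quad\text{on }\Sph^2\setminus\{-e_3\},\qquad
 \|u\|_{C^2(K^+)}=1.
\]
Since $u_j^+=-nv_j+O(v_j^2)$ at corresponding points, $v_j/\eps_j$ converges to
$-u/n$ in the coordinates $x'$. By \eqref{eq:dirichlet}, $u/n$ has finite
Dirichlet integral on the punctured disc. A point has zero capacity in dimension
two, so $u\in W^{1,2}(\Sph^2)$ and the equation holds weakly on all of $\Sph^2$.
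Therefore $u$ is the restriction of a linear function. By \eqref{eq:jet}, both
$u$ and its gradient vanish at $e_3$, so $u=0$. This contradicts
$\|u\|_{C^2(K^+)}=1$.
\end{proof}

\section{The energy gap}\label{sec:gap}

\subsection{Limits at the two-sphere level}

\begin{proposition}\label{prop:limit}
Let $\Sigma_j$ be closed connected surfaces with $H=1$, each having a double
point at $0$, and suppose that $|\Sigma_j|\to8\pi$. Then a subsequence converges
to $S(c_1)+S(c_2)$ for some unit vectors $c_1,c_2$, possibly equal. Moreover,
\begin{equation}\label{eq:limitnormal}
 D\omega(U)=\sum_{i=1}^2\int_{S(c_i)\cap U}(c_i-x)
 \qquad\text{for Borel sets }U\subset\R^3.
\end{equation}
\end{proposition}

\begin{proof}
By monotonicity, every unit ball centered on $\Sigma_j$ contains area at least
$\pi e^{-2}$. As the surfaces are connected, they lie in a fixed ball. Pass to a
subsequence that converges to a varifold $V$, of mass $8\pi$. We may also assume
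that the images of the area measures under $(x,N)$ converge to a measure
$\widetilde V$ on $\R^3\times\Sph^2$. It projects to the mass measure of $V$.
Letting $j\to\infty$ and then $\sigma\to0$ in \eqref{eq:LYscale}, we obtain
\begin{equation}\label{eq:LYlimit}
 4\pi\Theta(V,o)+\int_{\{x\ne o\}}\frac{(|x+N-o|^2-1)^2}{|x-o|^4}\,d\widetilde V\le8\pi
 \qquad\text{for all }o\in\R^3.
\end{equation}
Thus the density is at most two. Tangent cones of $V$ are limits of rescalings of
the $\Sigma_j$. By Lemma~\ref{lem:cones}, the density is therefore one or two at
each point of $\spt V$.

Let $\mathcal D$ be the closed set of points of density two. It contains $0$. Let
\[
 \mathcal C=\{x+N:(x,N)\in\spt\widetilde V\}.
\]
The spheres $S(c)$ with $c\in\mathcal C$ cover $\spt V$. By \eqref{eq:LYlimit},
each of them contains $\mathcal D$. We distinguish two cases.

Suppose first that $\mathcal D$ has at least three points. Then $\mathcal C$ has
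at most two. If $\mathcal C=\{c\}$, the measure $\widetilde V$ is supported on
$S(c)$ with its inward normal. Passing to the limit in \eqref{eq:first}, with
fields tangent to $S(c)$, shows that the multiplicity is constant. So
$V=2S(c)$. If $\mathcal C=\{c_1,c_2\}$ with $c_1\ne c_2$, then
$\mathcal D\subset S(c_1)\cap S(c_2)$ has area zero. Hence $V$ has multiplicity
one almost everywhere, and its mass forces $V=S(c_1)+S(c_2)$. In both situations
the normals point inward, which is \eqref{eq:limitnormal}.

Suppose next that $\mathcal D$ has at most two points. By \ref{F2}, the set
$\spt V\setminus\mathcal D$ is a smooth embedded surface with $H=1$. On it we
have $|w|=1$, since $0\in\mathcal D$. The derivative $dw=\mathrm{Id}-A$ is a
symmetric trace-free endomorphism of the tangent plane, so it is invertible
wherever it is nonzero. Near a point where $dw\ne0$, the relation
$w\cdot dw=0$ would show that $w$, and hence $x$, is normal to the surface. The
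surface would then be part of a sphere centered at $0$, on which $dw=0$, a
contradiction. Thus $w$ is locally constant. Each component of
$\spt V\setminus\mathcal D$ is therefore open and closed in a set
$S(c)\setminus\mathcal D$ with $|c|=1$. This set is connected, so the component
equals it. As the mass is $8\pi$, there are exactly two components, and the
conclusion follows again.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:gap}]
A closed surface in $\R^3$ cannot be minimal, so we may normalize $H=1$. Then
$\cW(\Sigma)=|\Sigma|$. Suppose that the theorem is false. There are then
nonround closed connected surfaces $\Sigma_j$ with
$\limsup_j|\Sigma_j|\le8\pi$. By Alexandrov's theorem \cite{Alexandrov}, each has
a double point, which we translate to $0$. By \eqref{eq:LY},
$|\Sigma_j|\to8\pi$. Proposition~\ref{prop:limit} gives a subsequence converging
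to $S(c_1)+S(c_2)$ with $|c_1|=|c_2|=1$.

If $c_1=-c_2$, a rotation gives a contradiction to
Proposition~\ref{prop:tangent}. Hence $|c_1-c_2|<2$. At each point
$o\in S(c_1)\cap S(c_2)$, formula \eqref{eq:limitnormal} gives
\[
 \lim_{r\to0}\frac{|D\omega(B_r(o))|}{\pi r^2}=|c_1+c_2-2o|=\sqrt{4-|c_1-c_2|^2}>0.
\]
Proposition~\ref{prop:curvature} applies at these points, and \ref{F2} applies at
all other points of the two spheres. It follows that $\sup_{\Sigma_j}|A|$ is
bounded independently of $j$.

Around any sequence of points $p_j\in\Sigma_j$, intrinsic discs of a fixed radius
therefore subconverge smoothly. The limit has $H=1$ and lies in
$S(c_1)\cup S(c_2)$, so its shape operator is the identity. Hence
$A\to\mathrm{Id}$ uniformly on $\Sigma_j$. For large $j$ the Gauss map
$N:\Sigma_j\to\Sph^2$ is then a covering, and it is a diffeomorphism because
$\Sigma_j$ is connected. Its Jacobian tends uniformly to one, so
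$|\Sigma_j|\to4\pi$. This contradicts $|\Sigma_j|\to8\pi$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iso}]
Consider a closed connected oriented immersed surface with mean curvature
function $H$. Under a variation $\varphi N$, the area has derivative
$-2\int H\varphi$ and the volume has derivative $-\int\varphi$. So the surface is
critical for $I$ exactly when $H$ is the constant $|\Sigma|/(3\Vol(\Sigma))$. In
that case $I(\Sigma)=\cW(\Sigma)/(4\pi)$. By Theorem~\ref{thm:gap}, this number
is either $1$ or at least $2+\kappa$.
\end{proof}

\end{document}
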